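\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\Var{\mathsf{Var}}
\def\HH{\mathcal{H}}
\def\FF{\mathcal{F}}
\def\QQ{\mathcal{Q}}

\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{exem}{Example}
\newtheorem{rem}{Remark}
\newenvironment{dem}{\vskip 2mm\noindent {\it Proof} :}{\hfill $\square$ \vskip 2mm}

\title{Subdiffusive concentration for attractive growth processes through a modified Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the height at time $t$ of any attractive, finite range growth process on $\ZZ^d$ with bounded gradients has variance at most $t\exp(-c(\log\log t)^2)$, and satisfies a Gaussian deviation inequality at this scale, uniformly in the initial condition. Evaporation is allowed. No passage time representation, invariant measure or regularity in the noise is required. This gives sublinear variance for biased height function dynamics in every dimension, and for the current of all nearest neighbour misanthrope processes with bounded occupation numbers.
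\vspace*{3mm}

\noindent{\bf Résumé}: Nous montrons que la hauteur au temps $t$ de tout processus de croissance attractif sur $\ZZ^d$, de portée finie et à gradients bornés, a une variance majorée par $t\exp(-c(\log\log t)^2)$ et vérifie une inégalité de déviation gaussienne à cette échelle, uniformément en la condition initiale. L'évaporation est permise.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Lattice models of deposition and evaporation, such as those of Kim and Kosterlitz \cite{KK} and of Forrest and Tang \cite{FT}, are the standard microscopic versions of the rough interfaces of Kardar, Parisi and Zhang \cite{KPZ}. We work with the following class. Fix integers $d,r\geq1$, and write $|\cdot|$ for the supremum norm on $\ZZ^d$ and $B_r=\{x\in\ZZ^d:|x|\leq r\}$. The state space $\HH$ is a set of functions $h:\ZZ^d\to\RR$ which is invariant under translations and closed under pointwise limits. We are given update rules $\varphi_u:\HH\to\HH$, indexed by $u\in[0,1]$ and jointly Borel, such that for all $u$ and all $h,h'\in\HH$:
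\begin{description}
\item[(H1)] $|h(x)-h(y)|\leq r|x-y|$ for all $x,y$;
\item[(H2)] $\varphi_uh=h$ outside $B_r$, and $|\varphi_uh-h|\leq r$;
\item[(H3)] if $m\geq0$ is an integer and $|h-h'|\leq m$ on $B_r$, then $|\varphi_uh-\varphi_uh'|\leq m$ on $B_r$.
\end{description}
The sites carry independent Poisson clocks of rate one. When the clock at $x$ rings, we draw an independent uniform mark $u$ and apply $\varphi_u$, translated so as to be centred at $x$. We call the resulting process $(h_t)_{t\geq0}$ an \emph{attractive growth process}. The name refers to (H3), which holds whenever the rules depend only on the heights in $B_r$, preserve the order, and commute with the addition of integers.

A typical case is the restricted solid-on-solid model with evaporation. There, each integer height goes up at rate $p_+$ and down at rate $p_-$, provided that neighbouring heights still differ by at most one. When $d=1$, the class also contains the integrated currents of partially asymmetric $K$-exclusion processes.

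According to the KPZ theory, the variance of $h_t(0)$ for a flat initial condition should be at most of order $t^{2/3}$ when $d=1$, and smaller in higher dimensions. Martingale arguments give the order $t$, possibly up to logarithmic factors. As far as we know, a bound $o(t)$ has been proved for irreversible models only when one of three additional structures is present.

The first is an explicit invariant measure or an exact formula; see for instance Bal\'azs and Sepp\"al\"ainen \cite{BS}, Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKSe}, and Toninelli \cite{To}. The second is a representation by passage times, which exists for some models without evaporation (see \cite{Se}, and Sudijono \cite{Su} for a linear variance bound obtained in this way). For First Passage Percolation, Benjamini, Kalai and Schramm \cite{BKS} obtained the order $t/\log t$. This was extended in \cite{BR,DHS}, and for rotationally invariant models a power of $t$ was recently gained by Basu, Sidoravicius and Sly \cite{BSS} and by Armstrong and Bou-Rabee \cite{AB}. The third is a Lipschitz dependence on a Gaussian noise. Under this assumption, Chatterjee \cite{Ch} obtained the order $t/\log t$ for a variant of the restricted solid-on-solid model with real heights and discrete time.

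In the last two cases, the sum of the squared influences of the noise variables is $O(t)$, because the influences are carried by a geodesic or by a backward random walk. We know of no such bound for integer heights which move in both directions. Whether attractiveness and bounded gradients alone force a sublinear variance thus appears to have been open, even for the model with rates $p_+>p_->0$ described above. We show that they do. Our main result, Theorem \ref{theo:main}, states in particular that for $t\geq t_0(d,r)$,
\begin{equation}
\label{eq:intro}
\sup_{h_0\in\HH}\;\sup_{x\in\ZZ^d}\;\Var(h_t(x))\leq t\exp\left(-\frac{(\log\log t)^2}{13}\right)\;,
\end{equation}
together with a Gaussian deviation bound at the corresponding scale. The right-hand side is eventually smaller than $t/(\log t)^A$ for every $A$. We do not reach the power saving predicted by the KPZ theory.

The proof goes through an abstract concentration inequality, Theorem \ref{theo:general}, which assumes no bound on the sum of the influences. It assumes instead that modifications of the noise at distant places act in parallel: their total effect is controlled by a maximum rather than by a sum. Several ingredients come from earlier work. Averaging over translations is due to \cite{BKS}. Applying a functional inequality to each martingale increment is due to Rossignol \cite{Ro} and to Falik and Samorodnitsky \cite{FS}, and Bena\"im and Rossignol \cite{BR} derived modified Poincar\'e inequalities on more general product spaces in this way. The inequality that we apply to the increments is a form of the global hypercontractivity of Keevash, Lifshitz, Long and Minzer \cite{KLLM}. We also use the sequential coupling of Marton \cite{Ma}. Finally, a gain over the Efron--Stein inequality is iterated across scales in \cite{BSS,AB}.

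The plan is the following. Section \ref{sec:poincare} contains the modified Poincar\'e inequality. We iterate it in Section \ref{sec:scales} and turn it into a concentration inequality in Section \ref{sec:general}. Growth processes are treated in Section \ref{sec:growth}, first in discrete time and then in continuous time.

\paragraph{Notation}
Expectation, variance and $L^2$ norm are written $\EE$, $\Var$ and $\|\cdot\|_2$. The cardinality of a finite set $I$ is $|I|$ or $\#I$. Constants $C_0,C_1$ depend only on $d$. Conditional expectations on a product space are always the versions obtained by integrating out coordinates.

\section{Hypercontractivity and a modified Poincar\'e inequality on product spaces}
\label{sec:poincare}

Let $(E,\mu)$ be a standard Borel probability space and $J$ a finite interval of integers. Let $\xi=(\xi_{j,x})_{j\in J,\,x\in\ZZ^d}$ be independent variables with law $\mu$. We call $\xi_j=(\xi_{j,x})_x$ a \emph{row} and $(\xi_{j,x})_j$ a \emph{column}. For $I\subset J$, the map $\tau_I$ translates the rows with index in $I$ by the first basis vector $e_1$ and leaves the others unchanged. We put $\tau=\tau_J$.

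\begin{defi}
\label{def:stable}
{\rm Let $\Lambda\geq1$ be an integer. A Borel function $f$ of $\xi$, depending on finitely many columns, is \emph{$\Lambda$-stable} if the following holds for every interval $I\subset J$.
\begin{description}
\item[(i)] Whenever $\xi$ and $\xi'$ have the same rows outside $I$,
$$|f(\xi)-f(\xi')|\leq\max_{x\in\ZZ^d}\#\{j\in I:\ \xi_j\mbox{ and }\xi'_j\mbox{ differ somewhere in }x+B_{\Lambda|I|}\}\;.$$
\item[(ii)] For every $\xi$, $|f(\tau_I\xi)-f(\xi)|\leq1$.
\end{description}}
\end{defi}

By (i), changing one row changes $f$ by at most $1$. Hence $f$ is bounded and $\Var(f)\leq|J|$. Stability is preserved by convex combinations, by composition with $\tau$, and by integrating out any set of rows. For the last operation, (ii) uses that the law of a row is translation invariant. Stability is also preserved if we freeze the rows outside a subinterval of $J$, or if we enlarge $J$ by rows on which $f$ does not depend.

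Suppose that the variables are grouped into independent blocks $\omega_1,\ldots,\omega_q$. Let $\EE_i$ be integration in $\omega_i$, and define
$$\Delta_i=\mathrm{Id}-\EE_i\;,\qquad\Delta_A=\prod_{i\in A}\Delta_i\;,\qquad T=\prod_{i=1}^q\frac{\mathrm{Id}+\EE_i}{2}\;.$$
We have the orthogonal Hoeffding decomposition $f=\sum_Sf_S$, where $S$ runs over the subsets of $\{1,\ldots,q\}$ and $f_S=\Delta_S\prod_{i\notin S}\EE_if$. In these terms,
$$Tf=\sum_S2^{-|S|}f_S\qquad\mbox{and}\qquad\Delta_Af=\sum_{S\supset A}f_S\;.$$
Our blocks will be far too large to satisfy a useful logarithmic Sobolev inequality. The next lemma holds for arbitrary blocks. It is a vector-valued form of an inequality of \cite{KLLM} (see also \cite{KLM}), and we include its short proof.

\begin{lemm}
\label{lem:hyper}
Let $G$ be a bounded measurable function of $(\omega_1,\ldots,\omega_q)$ with values in a separable real Hilbert space $H$, whose norm is written $|\cdot|$. Then, with $\omega_A=(\omega_i)_{i\in A}$,
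$$\EE|TG|^4\leq\sum_{A\subset\{1,\ldots,q\}}4^{-|A|}\,\EE\left[\EE\left(|\Delta_AG|^2\,\big|\,\omega_A\right)^2\right]\;.$$
\end{lemm}

\begin{dem}
Let $q=1$, $a=\EE G$ and $y=G-a$. We expand $|a+y/2|^4$, and use $\EE y=0$ and $\frac12|a||y|^3\leq\frac12|a|^2|y|^2+\frac18|y|^4$:
\begin{align*}
\EE|a+y/2|^4&\leq|a|^4+\tfrac32|a|^2\,\EE|y|^2+\tfrac12|a|\,\EE|y|^3+\tfrac1{16}\EE|y|^4\\
&\leq\left(\EE|G|^2\right)^2+\tfrac14\EE|y|^4\;.
\end{align*}
For $q\geq2$, let $T'$ be the product of the first $q-1$ factors of $T$. The case $q=1$, applied in the variable $\omega_q$, gives
$$\EE|TG|^4\leq\EE\left[\left(\EE_q|T'G|^2\right)^2\right]+\tfrac14\EE|T'\Delta_qG|^4\;.$$
In the first term, regard $G$ as a function of $q-1$ blocks with values in $L^2(\omega_q;H)$. The induction hypothesis bounds this term by the sum over the sets $A\not\ni q$. In the second term, apply the induction hypothesis for each fixed $\omega_q$. This gives the sum over the sets $A\ni q$.
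\end{dem}

For stable functions, we can now gain a logarithm over the Efron--Stein inequality.

\begin{prop}
\label{prop:poincare}
Let $\ell\geq\max\{2,\Lambda\}$ be an integer and suppose that $|J|=\ell^{16}$. Let the blocks $\omega_1,\ldots,\omega_q$, $q=\ell^{15}$, consist of $\ell$ consecutive rows each. If $f$ is $\Lambda$-stable and depends on at most $e^\ell$ columns, then
$$\Var(f)\leq\frac{12}{\log\ell}\sum_{i=1}^q\|\Delta_if\|_2^2+C_1\ell^{-1/4}|J|\;.$$
\end{prop}

\begin{dem}
Set $k=\ell^4$, $w=\ell^2$ and $b=\Lambda k$. We average over translations and then apply $T$ twice:
$$\bar f=\frac1w\sum_{i=0}^{w-1}f\circ\tau^{ib}\;,\qquad g_0=T\bar f\;,\qquad g=Tg_0\;.$$
These three functions are $\Lambda$-stable. By (ii), $|f-\bar f|\leq wb\leq\ell^7$, so that
\begin{equation}
\label{eq:average}
\Var(T^2f)\leq2\Var(g)+2\ell^{14}\;.
\end{equation}
Most of the proof consists in bounding $\Var(g)$.

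Partition $\ZZ^d$ into the \emph{boxes} $bz+\{0,\ldots,b-1\}^d$, $z\in\ZZ^d$, ordered lexicographically in $z$. This order is translation invariant. A \emph{cell} is a pair $v=(j,Q)$ with $j\in J$ and $Q$ a box, and we write $\xi_v=(\xi_{j,x})_{x\in Q}$. Cells are ordered first by $j$ and then by $Q$. Let $\FF_v$ and $\FF_{v-}$ be generated by the $\xi_{v'}$ with $v'\leq v$ and $v'<v$ respectively, and put
$$m_v\psi=\EE(\psi|\FF_v)-\EE(\psi|\FF_{v-})\;.$$
The $m_v$ are mutually orthogonal projections, and they commute with the $\EE_i$. If $\psi$ is stable, only finitely many $m_v\psi$ are nonzero, and their sum is $\psi-\EE\psi$. Moreover, since one row changes $\psi$ by at most $1$,
\begin{equation}
\label{eq:row}
|m_{j,Q}\psi|\leq1\;,\qquad\Big|\sum_{Q'\leq Q}m_{j,Q'}\psi\Big|\leq1\;,\qquad\sum_Q\|m_{j,Q}\psi\|_2^2\leq1\;.
\end{equation}

Split $J$ into $\ell^{12}$ \emph{windows} of $k$ consecutive rows. Fix one window $W$, and define
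$$D=\sum_{j\in W}\sum_Qm_{j,Q}\;,\qquad Z_Q=\sum_{j\in W}(m_{j,Q}\,g)^2\;.$$
From now on $v$ runs over the cells of $W$. We first show that no box carries much of the quadratic variation of $g$. Note that $\ell^6=k^{3/2}$, whereas a single box with $Z_Q$ of order $k$ would contribute $k^2$.

\begin{lemm}
\label{lem:spread}
We have $\sum_Q\EE(Z_Q^2)\leq4\ell^6$.
\end{lemm}

\begin{dem}
Let $G_Q=(m_{j,Q}\,g_0)_{j\in W}$, with values in the Euclidean space $\RR^k$. Then $Z_Q=|TG_Q|^2$. Lemma \ref{lem:hyper} and Jensen's inequality give
\begin{equation}
\label{eq:twosums}
\sum_Q\EE(Z_Q^2)\leq\sum_Q\left(\EE|G_Q|^2\right)^2+\sum_{A\neq\emptyset}4^{-|A|}\,\EE\Big[\Big(\sum_Q|\Delta_AG_Q|^2\Big)^2\Big]\;.
\end{equation}

{\bf Bound on the first sum.}
Fix $j$ and $Q$. By translation invariance, the numbers $\|m_{j,Q}(f\circ\tau^{ib})\|_2$, $0\leq i<w$, are the numbers $\|m_{j,Q'}f\|_2$ for $w$ distinct boxes $Q'$. Since $T$ is a contraction, convexity and (\ref{eq:row}) yield
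$$\|m_{j,Q}\,g_0\|_2^2\leq\|m_{j,Q}\bar f\|_2^2\leq\frac1w\sum_{Q'}\|m_{j,Q'}f\|_2^2\leq\frac1w\;.$$
Thus $\EE|G_Q|^2\leq k/w$ for each $Q$, while $\sum_Q\EE|G_Q|^2\leq k$ by (\ref{eq:row}). The first sum in (\ref{eq:twosums}) is therefore at most $k^2/w=\ell^6$.

{\bf Bound on the second sum.}
Let $A\neq\emptyset$ and $\psi=\Delta_Ag_0$. One block changes $g_0$ by at most $\ell$, and each $\Delta_i$ at most doubles the supremum norm. Hence $|\psi|\leq a$, where $a=2^{|A|-1}\ell$. The martingale differences $d_v=m_v\psi$ satisfy
$$|d_v|\leq2a\;,\qquad\EE\Big(\sum_{v'>v}d_{v'}^2\,\Big|\,\FF_v\Big)\leq a^2\;,\qquad\sum_vd_v^2=\sum_Q|\Delta_AG_Q|^2\;.$$
It follows that
$$\EE\Big[\Big(\sum_vd_v^2\Big)^2\Big]\leq2\sum_v\EE\Big(d_v^2\sum_{v'\geq v}d_{v'}^2\Big)\leq10a^2\|D\psi\|_2^2=\frac52\,4^{|A|}\ell^2\,\|\Delta_ADg_0\|_2^2\;.$$
Now $Dg_0=TD\bar f$, and a set $S$ has $2^{|S|}$ subsets. Therefore
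$$\sum_A\|\Delta_ADg_0\|_2^2=\sum_S2^{|S|}4^{-|S|}\|(D\bar f)_S\|_2^2\leq\|D\bar f\|_2^2\leq k\;.$$
The second sum in (\ref{eq:twosums}) is thus at most $\frac52\ell^2k=\frac52\ell^6$.
\end{dem}

Next, we show that a quadratic variation which is spread out in this way must be small. This is where the maximum in condition (i) is used.

\begin{lemm}
\label{lem:coupling}
We have $\|Dg\|_2^2\leq C_0\ell^{7/2}$.
\end{lemm}

\begin{dem}
Let $\QQ$ be the set of boxes on which $g$ depends. We may assume that it is not empty, and we ignore the other boxes. We have $|\QQ|\leq we^\ell\leq e^{3\ell}$. Define
$$s_v=\EE\left((m_vg)^2\,|\,\FF_{v-}\right)^{1/2}\;,\qquad Y_Q=\sum_{j\in W}s_{j,Q}^2\;.$$
Since $\sum_{i\leq j}s_{i,Q}^2$ is $\FF_{(j,Q)-}$-measurable,
$$\EE(Y_Q^2)\leq2\sum_j\EE\Big(s_{j,Q}^2\sum_{i\leq j}s_{i,Q}^2\Big)\leq2\EE(Z_QY_Q)\leq2\|Z_Q\|_2\|Y_Q\|_2\;.$$
Hence, by Lemma \ref{lem:spread},
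\begin{equation}
\label{eq:maxY}
\EE\max_Q\sqrt{Y_Q}\leq\Big(\sum_Q\EE(Y_Q^2)\Big)^{1/4}\leq2\ell^{3/2}\;.
\end{equation}

{\bf Stopping.}
Let $U=\ell^{5/2}$. Let $(M_v)$ be the martingale $\sum_{v'\leq v}m_{v'}g$, started at the beginning of $W$ and stopped as soon as its absolute value exceeds $U$. Write $M$ for its final value. By (\ref{eq:row}), $|M_v|\leq U+1\leq2U$. If stopping occurs, then by (\ref{eq:row}) again, the absolute value of the unstopped martingale exceeds $U-1\geq U/2$ at the end of some row. By the maximal Azuma inequality over the $k$ rows, this has probability at most $2\exp(-U^2/(8k))=2e^{-\ell/8}$. If stopping does not occur, then $M=Dg$. As $|Dg|\leq k$,
\begin{equation}
\label{eq:stop}
\|Dg\|_2^2\leq\|M\|_2^2+2\ell^8e^{-\ell/8}\;.
\end{equation}

{\bf Change of measure.}
Let $\xi'$ have density $1+M/(4U)$ with respect to the law of $\xi$. This density lies in $[1/2,3/2]$. The increments of $M$ are those of $g$ multiplied by predictable indicators, so $\EE(gM)=\|M\|_2^2$ and
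\begin{equation}
\label{eq:gain}
\EE g(\xi')-\EE g(\xi)=\frac{\|M\|_2^2}{4U}\;.
\end{equation}
The rows of $\xi'$ before $W$ have their original law. So do the rows after $W$, independently of the rest. Given the earlier cells, the law of $\xi'_v$ has density
$$\frac{4U+M_v}{4U+M_{v-}}=1+\frac{M_v-M_{v-}}{4U+M_{v-}}$$
with respect to the law of $\xi_v$. The denominator is at least $2U$. The total variation distance $p_v$ between these two laws is therefore at most $s_v(\xi')/(4U)$.

{\bf Coupling.}
We construct $\xi$ and $\xi'$ together. They are equal outside $W$. Inside $W$ we proceed cell by cell, each time with a maximal coupling of the two laws above. The conditional law of $\xi_v$ given the joint past is always its original law, so $\xi$ has the right distribution. Given the joint past, $\xi_v\neq\xi'_v$ with probability $p_v$. Put
$$N_Q=\#\{j\in W:\xi_{j,Q}\neq\xi'_{j,Q}\}\;,\qquad P_Q=\sum_{j\in W}p_{j,Q}\leq\frac{\sqrt{kY_Q(\xi')}}{4U}\;.$$
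Since $1+(e-1)p\leq e^{2p}$, successive conditioning gives $\EE\exp(N_Q-2P_Q)\leq1$. Hence $\EE\max_Q(N_Q-2P_Q)\leq\log|\QQ|\leq3\ell$. By (\ref{eq:maxY}) and the bound $3/2$ on the density,
$$\EE\max_QN_Q\leq3\ell+2\cdot\frac{\sqrt k}{4U}\cdot\frac32\cdot2\ell^{3/2}=\frac92\,\ell\;.$$
A cube $x+B_{\Lambda k}$ meets at most $3^d$ boxes. Condition (i) with $I=W$ thus gives $|g(\xi')-g(\xi)|\leq3^d\max_QN_Q$. Comparing with (\ref{eq:gain}), we obtain $\|M\|_2^2\leq18\cdot3^d\,\ell^{7/2}$, and the lemma follows from (\ref{eq:stop}).
\end{dem}

{\bf End of the proof.}
Summing Lemma \ref{lem:coupling} over the $\ell^{12}$ windows gives $\Var(g)\leq C_0\ell^{-1/2}|J|$. By (\ref{eq:average}), with $C_1=2C_0+2$,
$$\sum_{S\neq\emptyset}16^{-|S|}\|f_S\|_2^2=\Var(T^2f)\leq C_1\ell^{-1/2}|J|\;.$$
If $|S|\leq(\log\ell)/12$, then $16^{|S|}\leq\ell^{1/4}$, because $\log16<3$. These sets contribute at most $C_1\ell^{-1/4}|J|$ to $\Var(f)$. The other sets contribute at most
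$$\frac{12}{\log\ell}\sum_S|S|\,\|f_S\|_2^2=\frac{12}{\log\ell}\sum_{i=1}^q\|\Delta_if\|_2^2\;.$$
\end{dem}

\section{Extension from one scale to many scales}
\label{sec:scales}

The quantity $\|\Delta_if\|_2^2$ in Proposition \ref{prop:poincare} is an average of variances of stable functions of $\ell$ rows. The proposition can therefore be applied to its own right-hand side. We write
$$\sigma_n^2=n\exp\left(-\frac{(\log\log n)^2}{12}\right)\;,\qquad L_n=\left\lceil\exp\sqrt{\log n}\,\right\rceil\;.$$

\begin{coro}
\label{coro:scales}
For every $n\geq n_0(d)$, there is an integer $1\leq\ell\leq n^{1/4}$ with the following property. If $\Lambda\leq L_n$, and if $f$ is a $\Lambda$-stable function of at most $\ell$ rows which depends on at most $e^{L_n}$ columns, then
$$\Var(f)\leq\frac{\ell}{2n}\,\sigma_n^2\;.$$
\end{coro}

\begin{dem}
Let $\ell_i=L_n^{16^i}$ for $i\geq0$. Let $v_i$ be the supremum of $\Var(f)/\ell_i$ over the $\Lambda$-stable functions of $\ell_i$ rows which depend on at most $e^{L_n}$ columns. Then $v_0\leq1$.

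Apply Proposition \ref{prop:poincare} with $\ell=\ell_i$ to such a function of $\ell_{i+1}$ rows. By freezing all blocks but one, we see that each term of the sum is at most $\ell_iv_i$. With $\varepsilon=12/\sqrt{\log n}$, this gives
$$v_{i+1}\leq\varepsilon v_i+C_1L_n^{-1/4}\;.$$
For large $n$ we have $\varepsilon\leq1/2$, and so $v_i\leq\varepsilon^i+2C_1L_n^{-1/4}$ for all $i$.

Take $\ell=\ell_i$, where $i$ is the largest index such that $\ell_i\leq n^{1/4}$. Then
$$i=\frac{\log\log n}{2\log16}+O(1)\;,\qquad\varepsilon^i=\exp\left(-(1+o(1))\frac{(\log\log n)^2}{4\log16}\right)\;.$$
Since $4\log16<12$, both $\varepsilon^i$ and $L_n^{-1/4}$ are $o(\sigma_n^2/n)$.
\end{dem}

\section{A general Gaussian concentration inequality}
\label{sec:general}

The gain in Corollary \ref{coro:scales} is already achieved on intervals much shorter than $\sqrt n$, whatever the values of the other rows. It therefore passes to the tails by a martingale inequality. We use the Bernstein form of Freedman's inequality \cite{Fr}.

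\begin{lemm}
\label{lem:freedman}
Let $X$ be a sum of finitely many martingale differences, each bounded by $\ell$ in absolute value. Suppose that the sum of their conditional variances is almost surely at most $\sigma^2$. Then, for every $y>0$,
$$\PP(|X|\geq y)\leq2\exp\left(-\frac{y^2}{2\sigma^2+2\ell y/3}\right)\;.$$
\end{lemm}

\begin{theo}
\label{theo:general}
Let $n\geq n_1(d)$ and $\Lambda\leq L_n$. Let $f$ be a $\Lambda$-stable function of $n$ rows which depends on at most $e^{L_n}$ columns. Then $\Var(f)\leq\sigma_n^2$, and for every $0\leq\lambda\leq n^{1/5}$,
$$\PP\left(|f-\EE f|\geq\lambda\sigma_n\right)\leq2e^{-\lambda^2/3}\;.$$
\end{theo}

\begin{dem}
Take $\ell$ from Corollary \ref{coro:scales}. Split the rows into at most $2n/\ell$ intervals of length at most $\ell$, and reveal these intervals in order. Consider one of them. If we freeze the earlier rows and integrate out the later ones, we get a $\Lambda$-stable function of the rows of this interval. The corresponding martingale increment of $f$ is therefore bounded by $\ell$, and its conditional variance is at most $\ell\sigma_n^2/(2n)$. The conditional variances add up to at most $\sigma_n^2$, which proves the first claim.

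For large $n$ we have $\ell\lambda\leq n^{9/20}\leq\sigma_n$. The second claim then follows from Lemma \ref{lem:freedman} with $y=\lambda\sigma_n$.
\end{dem}

\begin{rem}
{\rm The threshold $n_1$ does not depend on $(E,\mu)$, and $\Lambda$ may grow with $n$. Both facts are needed in continuous time. Condition (ii) of Definition \ref{def:stable} cannot be dropped: for Bernoulli variables, $f=\sum_j\xi_{j,0}$ satisfies (i) and has linear variance.}
\end{rem}

\section{Application to attractive growth processes}
\label{sec:growth}

It costs nothing to treat more general quantities than a single height. We call $\Phi:\HH\to\RR$ an \emph{observable of radius $t$} if
$$|\Phi(h)-\Phi(h')|\leq\max_{x\in B_t}|h(x)-h'(x)|\qquad\mbox{for all }h,h'\in\HH\;.$$
Examples are $h(0)$, and the maximum or the minimum of $h$ on $B_t$.

\subsection{Discrete time}

\begin{defi}
\label{def:scheme}
{\rm Let $\Lambda\geq1$ be an integer. A Borel map $\Psi:\HH\times E^{\ZZ^d}\to\HH$ which commutes with translations is a \emph{growth scheme of range $\Lambda$} if:
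\begin{description}
\item[(a)] $|h(x)-h(y)|\leq\Lambda|x-y|$ for all $h\in\HH$ and all $x,y$;
\item[(b)] $|\Psi(h,\zeta)-h|\leq\Lambda$ for all $h$ and $\zeta$;
\item[(c)] if $m\geq0$ is an integer, and if $\zeta=\zeta'$ and $|h-h'|\leq m$ on $x+B_\Lambda$, then
$$|\Psi(h,\zeta)(x)-\Psi(h',\zeta')(x)|\leq m\;.$$
\end{description}}
\end{defi}

No regularity is assumed in the variable $\zeta$. Given $h_0\in\HH$, we put $h_j=\Psi(h_{j-1},\xi_j)$ for $j\geq1$.

\begin{prop}
\label{prop:discrete}
Let $n\geq n_2(d)$, and let $\Psi$ be a growth scheme of range $\Lambda\leq L_n$. For every $h_0\in\HH$ and every observable $\Phi$ of radius $n$, the variable $F=\Phi(h_n)$ satisfies $\Var(F)\leq4\Lambda^2\sigma_n^2$ and
$$\PP\left(|F-\EE F|\geq2\Lambda\lambda\sigma_n\right)\leq2e^{-\lambda^2/3}\qquad\mbox{for }0\leq\lambda\leq n^{1/5}\;.$$
\end{prop}

\begin{dem}
By (c) with $m=0$, $F$ depends only on the columns in $B_{(\Lambda+1)n}$. For large $n$ there are fewer than $e^{L_n}$ of them. By Theorem \ref{theo:general}, it suffices to show that $F/(2\Lambda)$ is $\Lambda$-stable. Observe that, by (c), two profiles which differ everywhere by at most an integer $m$ keep this property while they are driven by the same rows. Let $I=\{a+1,\ldots,a+k\}$.

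{\bf Condition (i).}
Let $\xi$ and $\xi'$ agree outside $I$, and let $h_j$ and $h'_j$ be the corresponding profiles. Define the integers
$$\delta_j(x)=\left\lceil\frac{|h_j(x)-h'_j(x)|}{2\Lambda}\right\rceil\;.$$
We compare both $h_j(x)$ and $h'_j(x)$ with $\Psi(h'_{j-1},\xi_j)(x)$. By (b) and (c),
$$\delta_j(x)\leq\max_{y\in x+B_\Lambda}\delta_{j-1}(y)+\mathbf{1}\{\xi_j\mbox{ and }\xi'_j\mbox{ differ somewhere in }x+B_\Lambda\}\;.$$
Starting from $\delta_a=0$ and iterating $k$ times,
$$\delta_{a+k}(x)\leq\#\{j\in I:\ \xi_j\mbox{ and }\xi'_j\mbox{ differ somewhere in }x+B_{\Lambda k}\}\;.$$
The later rows are common, so $|F(\xi)-F(\xi')|\leq2\Lambda\max_x\delta_{a+k}(x)$, as required.

{\bf Condition (ii).}
Let $\Psi_I(h,\xi)$ be the result of applying the rows of $I$ to $h$, and let $\tau$ also denote translation of profiles by $e_1$. Then
$$\Psi_I(h_a,\tau_I\xi)=\tau\,\Psi_I(\tau^{-1}h_a,\xi)\;.$$
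By (a), $|\tau^{-1}h_a-h_a|\leq\Lambda$, and hence $|\Psi_I(\tau^{-1}h_a,\xi)-h_{a+k}|\leq\Lambda$. By (a) again, the final translation changes the profile by at most $\Lambda$. The later rows are common, so $|F(\tau_I\xi)-F(\xi)|\leq2\Lambda$.
\end{dem}

\subsection{Continuous time}

We return to the setting of Section \ref{sec:intro}, and first recall the construction of the process. A \emph{chain} is a sequence of clock rings with increasing times, in which consecutive sites are at distance at most $2r$. Let $\kappa=(4r+1)^d$. In a time interval of length $s$, the expected number of chains of $p$ rings which end at a given site is
\begin{equation}
\label{eq:chains}
\kappa^{p-1}s^p/p!\;.
\end{equation}
By (H2) and by (H3) with $m=0$, an update at $y$ reads and modifies only the heights in $y+B_r$. Thus $h_t(x)$ is obtained by applying, in chronological order, the rings which belong to chains ending in $x+B_r$ by time $t$. By (\ref{eq:chains}), there are almost surely finitely many of them. Since $\HH$ is closed, $h_t\in\HH$.

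Here is our main result. By translation, it contains (\ref{eq:intro}).

\begin{theo}
\label{theo:main}
There exists $t_0=t_0(d,r)$ such that the following holds for every process satisfying {\rm(H1)}, {\rm(H2)} and {\rm(H3)}. Let $t\geq t_0$ and
$$K_t=t\exp\left(-\frac{(\log\log t)^2}{13}\right)\;.$$
For every $h_0\in\HH$ and every observable $\Phi$ of radius $t$, we have $\Var(\Phi(h_t))\leq K_t$, and for every $0\leq\lambda\leq\log t$,
$$\PP\left(|\Phi(h_t)-\EE\Phi(h_t)|\geq\lambda\sqrt{K_t}\right)\leq3e^{-\lambda^2/3}\;.$$
\end{theo}

\begin{dem}
We compare the process with a growth scheme of polylogarithmic range. Set
$$n=\lceil t\rceil\;,\qquad p=\lceil(\log t)^2\rceil\;,\qquad\Lambda=4rp\;.$$
Cut $(0,t]$ into $n$ \emph{slabs} of length $t/n\leq1$. Let $\xi_{j,x}$ be the finite set of marked rings at $x$ in slab $j$, with times measured from the beginning of the slab. These variables are independent and identically distributed. Simultaneous rings have probability zero. To have everything defined pointwise, we order them lexicographically by site.

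We \emph{discard} a ring if it is the last ring of a chain of $p+1$ rings within its slab. Let $\Psi(h,\xi_j)$ be the result of applying to $h$ the rings of slab $j$ which are not discarded. These rings contain no chain of more than $p$ rings, so $\Psi$ is well defined by the construction above. It takes its values in $\HH$ and commutes with translations.

\begin{lemm}
\label{lem:truncation}
The map $\Psi$ is a growth scheme of range $\Lambda$. If no ring of slab $j$ in $x+B_\Lambda$ is discarded, then $\Psi(h,\xi_j)(x)$ is the height at $x$ obtained by applying to $h$ all the rings of this slab.
\end{lemm}

\begin{dem}
Condition (a) follows from (H1). The retained rings in $x+B_r$ form a chain, so there are at most $p$ of them. By (H2) they change the height at $x$ by at most $rp$, which gives (b).

The updates used to compute $\Psi(h,\xi_j)(x)$ belong to chains of at most $p$ rings ending in $x+B_r$. They therefore act inside $x+B_{2rp}$. Whether a ring in this cube is discarded is determined by the rings in $x+B_{4rp}$. Under the hypothesis of (c), the same finite sequence of updates is thus applied to $h$ and to $h'$. By (H2) and (H3), each update preserves the bound $|h-h'|\leq m$ on $x+B_\Lambda$. This proves (c).

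Finally, suppose that no ring in $x+B_\Lambda$ is discarded. Then every chain of the slab which ends in $x+B_r$ has at most $p$ rings. It lies in $x+B_\Lambda$, and so all its rings are retained.
\end{dem}

Let $\hat h_0=h_0$ and $\hat h_j=\Psi(\hat h_{j-1},\xi_j)$. Put $F=\Phi(h_t)$ and $\hat F=\Phi(\hat h_n)$. Suppose that no ring in $B_{(\Lambda+1)n}\times(0,t]$ is discarded. By Lemma \ref{lem:truncation} and induction on $j$, $\hat h_j=h_{jt/n}$ on $B_{n+\Lambda(n-j)}$, and hence $F=\hat F$. Therefore (\ref{eq:chains}) gives, for large $t$,
\begin{equation}
\label{eq:agree}
\PP(F\neq\hat F)\leq n\,|B_{(\Lambda+1)n}|\,\frac{\kappa^p}{(p+1)!}\leq e^{-2(\log t)^2}\;.
\end{equation}
Moreover, $|\hat F-\Phi(h_0)|\leq\Lambda n$, and $|F-\Phi(h_0)|$ is at most $r$ times the number of rings in $B_{n+r}\times(0,t]$. The fourth moment of $F-\hat F$ is thus bounded by a power of $t$. By (\ref{eq:agree}) and the Cauchy--Schwarz inequality, $\|F-\hat F\|_2\leq1$ for large $t$.

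For large $t$, we also have $\Lambda\leq L_n$, $\log t\leq n^{1/5}$ and
\begin{equation}
\label{eq:absorb}
2\Lambda\sigma_n+1\leq\sqrt{K_t}\;,
\end{equation}
since $\log\Lambda=O(\log\log t)$. Proposition \ref{prop:discrete} then applies to $\hat F$, and yields
$$\sqrt{\Var(F)}\leq2\Lambda\sigma_n+1\leq\sqrt{K_t}\;.$$
The deviation bound is trivial when $\lambda<1$. Let $1\leq\lambda\leq\log t$. If $F=\hat F$ and $|F-\EE F|\geq\lambda\sqrt{K_t}$, then $|\hat F-\EE\hat F|\geq2\Lambda\lambda\sigma_n$ by (\ref{eq:absorb}). Consequently,
$$\PP\left(|F-\EE F|\geq\lambda\sqrt{K_t}\right)\leq2e^{-\lambda^2/3}+e^{-2(\log t)^2}\leq3e^{-\lambda^2/3}\;.$$
All the conditions imposed on $t$ involve only $d$ and $r$.
\end{dem}

For a random initial condition, the variance may be of order $t$. This happens for the stationary asymmetric exclusion process away from the characteristic (Ferrari and Fontes \cite{FF}). The next corollary shows that, in our class, fluctuations of size $\sqrt t$ always come from the initial condition alone.

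\begin{coro}
\label{coro:initial}
Assume {\rm(H1)}, {\rm(H2)} and {\rm(H3)}, and let $h_0$ be any random element of $\HH$ which is independent of the clocks and marks. Then almost surely, for every $A>0$, as $t\to\infty$ along the integers,
$$\max_{x\in B_t}\left|h_t(x)-\EE(h_t(x)\,|\,h_0)\right|=o\left(\frac{\sqrt t}{(\log t)^A}\right)\;.$$
\end{coro}

\begin{dem}
Condition on $h_0$, and apply Theorem \ref{theo:main} at each site with $\lambda=\log t$. The maximum exceeds $\sqrt{K_t}\log t$ with probability at most $3|B_t|e^{-(\log t)^2/3}$. This is summable in $t$, and the Borel--Cantelli lemma applies.
\end{dem}

\subsection{Examples}

Let $\mathcal N\subset\ZZ^d\setminus\{0\}$ be a finite set containing $\pm e_1,\ldots,\pm e_d$, let $c:\mathcal N\to\ZZ$, and put
$$\HH=\{h:\ZZ^d\to\ZZ\ :\ h(x+y)-h(x)\leq c(y)\mbox{ for all }x\in\ZZ^d,\ y\in\mathcal N\}\;.$$
Then (H1) holds and $\mathcal N\subset B_r$ for $r$ large enough. Let the rates $c_+(h),c_-(h)\in[0,1/2]$ be functions of the differences $h(y)-h(0)$, $y\in B_r$. Other bounded rates reduce to these by a change of time unit. Suppose that $c_+$ is nondecreasing and $c_-$ is nonincreasing in these differences, and that each rate vanishes when the corresponding move would leave $\HH$. The rule $\varphi_u$ raises $h(0)$ by one if $u<c_+(h)$, and lowers it by one if $u>1-c_-(h)$.

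Condition (H2) is clear. To check (H3), suppose that $h\leq h'+m$ on $B_r$. A given mark allows moves in one direction only, so the inequality persists if it is strict at $0$. If $h(0)=h'(0)+m$, then $c_+(h)\leq c_+(h')$ and $c_-(h)\geq c_-(h')$, and it persists again. Theorem \ref{theo:main} therefore covers the following models.

\begin{exem} {\bf Biased dynamics of height functions.}

{\rm Take $c_\pm=p_\pm$ whenever the move stays in $\HH$, with arbitrary $p_+$ and $p_-$. The constraints $|h(x+e_i)-h(x)|\leq1$ give the restricted solid-on-solid model with evaporation. The constraints $h(x+e_i)-h(x)\in\{0,1\}$ give the hypercube stacking model of \cite{FT}, after an affine change of heights. When $d=2$, adding the constraint $h(x+e_1+e_2)-h(x)\in\{0,1\}$ gives the biased single-flip dynamics of lozenge tilings.}
\end{exem}

\begin{exem} {\bf Misanthrope processes.}

{\rm Let $d=1$, and regard $\eta(x)=h(x)-h(x-1)\in\{0,\ldots,K\}$ as a number of particles. A particle jumps from $x$ to $x\pm1$ at rate $b_\pm(\eta(x),\eta(x\pm1))$. As in \cite{CT}, the functions $b_\pm$ are nondecreasing in the first variable and nonincreasing in the second, with $b_\pm(0,\cdot)=b_\pm(\cdot,K)=0$. This is the case $c_-=b_+(\eta(0),\eta(1))$ and $c_+=b_-(\eta(1),\eta(0))$. The net current through the bond $(x,x+1)$ up to time $t$ is $h_0(x)-h_t(x)$. Its variance is thus $O(K_t)$, uniformly over deterministic initial configurations. The invariant measures need not be product measures, so the partially asymmetric $K$-exclusion process is included.}
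\end{exem}

\begin{rem}
{\rm Some control of the gradients is necessary: random deposition, in which the columns grow independently, satisfies (H2) and (H3) and has linear variance. We used (H1) only to bound the cost of a translation by its length. Since the translations in Proposition \ref{prop:poincare} must be longer than a window, each step of the iteration raises the scale to a fixed power. This is why only about $\log\log t$ steps are available, and why the argument stops short of a bound $t^{1-c}$.}
\end{rem}

\end{document}
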